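\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb,amsthm}

\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}.}
\newcommand{\stat}[1]{\par\medskip\noindent{\bf #1}.}
\newcommand{\pf}{\par\medskip\noindent{\it Proof}. }

\begin{document}

\title[Degree of irrationality]{On the degree of irrationality of varieties of large Albanese dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex projective variety of large Albanese dimension $n$ has degree of irrationality greater than $2n-n^{3/4}$. This applies to every abelian variety of dimension $n$. The previous lower bounds were $n+1$ in general, and $(3n+1)/2$ for very general abelian varieties.
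\end{abstract}

\maketitle

\noindent{\bf Introduction}.
The degree of irrationality $\irr(X)$ of an irreducible complex projective variety $X$ of dimension $n$ is the least degree of a dominant rational map $X\dashrightarrow\bbP^n$; see [CM] for a survey. For an abelian variety, Alzati and Pirola [AP] proved
$$\irr(X)\geq n+1\ ,$$
extending a result of Sommese on morphisms. Their argument works whenever $X$ has maximal Albanese dimension, and Voisin [V] obtained a version for orbits of zero-cycles under rational equivalence. Equality occurs for $n=2$ by [TY], and for $n=3$; see [HJY], where also the degree of irrationality of every abelian surface is determined. For {\it very general} abelian varieties of dimension $n\geq3$ the bound was raised to $n+2$ by Martin [M], and to $(3n+1)/2$ by Colombo, Martin, Naranjo and Pirola [CMNP]. Both proofs move the abelian variety in its moduli space. The authors of [CMNP] leave open whether the bound $n+1$ is sharp in higher dimensions.

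The main result of this paper (theorem 1) is that for all large $n$
$$\irr(X)\ >\ 2n-n^{3/4}$$
holds for {\it every} variety $X$ of maximal Albanese dimension $n$. So the bound $n+1$ is attained in only finitely many dimensions, and asymptotically it can be doubled. The result also improves the bound of [CMNP], without a genericity assumption. We have not computed from which $n$ on the inequality holds, and we do not decide whether the true growth is superlinear. As an application we bound the degree of conormal Gau\ss\ mappings from below (theorem 3).

The proof has two parts. The holomorphic $1$-forms of $X$ turn a general fiber of a map of degree $d$ into $d$ points of the Gra\ss mann variety $Gr(n,2n)$. Together with one further point they satisfy a Cayley--Bacharach condition. We first show that for $d\leq 2n-n^{3/4}$ all these points lie on a rational curve of degree less than $d$. Using that the forms are closed, we then put a cyclic base change of $X$ into a pencil defined by a polynomial of degree $d$ on this curve. The monodromy of the pencil at infinity has an eigenvalue close to $1$ and different from $1$, and there is no room for all of its Galois conjugates.

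Obtaining Cayley--Bacharach conditions from traces of forms goes back to Mumford and is standard in the subject [AP], [BDELU]. On Gra\ss mann varieties such conditions were studied by Bastianelli [B] and by Bastianelli and Picoco [BP], who bound the linear span of the subspaces. The differentiation in lemma 2 is the device of Terracini's lemma. The equation in lemma 8 is of the type known from reductions of dispersionless integrable systems [GT], and the final use of roots of unity resembles the Reid--Tai type arguments in [KL].

The paper is organized as follows. In \S1 we state the results and deduce theorems 2 and 3 from theorem 1. In \S2 we prove a general position property of the fibers. In \S3 we construct a rational curve through more than half of the points, and in \S4 we show that it contains all of them. The pencil is constructed in \S5, and its monodromy is studied in \S6.

\head{\S1 Notations and preliminary remarks}
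Varieties are defined over $\bbC$. Holomorphic forms on a variety are understood to be forms on a smooth projective model. The Albanese dimension is the largest number of holomorphic $1$-forms with nonzero wedge product. There is an absolute constant $n_0$ such that the following three theorems hold for $n\geq n_0$.

\stat{Theorem 1} {\it Let $X$ and $B$ be smooth projective varieties of dimension $n$. Suppose that $X$ has Albanese dimension $n$, and that $H^0(B,\Omega^j_B)=0$ for all $j>0$. Then every dominant rational map $X\dashrightarrow B$ has degree $d>2n-n^{3/4}$.}

\stat{Theorem 2} {\it An irreducible projective variety $X$ of Albanese dimension at least $n$ satisfies $\irr(X)>2n-n^{3/4}$. In particular this holds for every abelian variety of dimension $n$, and for every variety dominating one.}

\pf Let $f:X\dashrightarrow\bbP^{\dim X}$ be dominant. Choose $n$ holomorphic $1$-forms that are independent at a general point $p$, and a general $\bbP^n$ through $f(p)$. The component of $f^{-1}(\bbP^n)$ through $p$ has dimension and Albanese dimension $n$, and its degree over $\bbP^n$ is at most $\deg(f)$. Now apply theorem 1. \qed

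\stat{Theorem 3} {\it Let $Y$ be an irreducible subvariety of dimension $n$ of an abelian variety $A$, with finite stabilizer. Then the Gau\ss\ mapping from the projective conormal variety of $Y$ to $\bbP(T_0^*A)$ has degree greater than $2n-n^{3/4}$.}

\pf Source and target have the same dimension, and the mapping is dominant by Weissauer's theorem [W, theorem 1]. The source dominates $Y$, so theorem 2 applies. \qed

\medskip
{\it Concerning the proof of theorem 1}. For the rest of the paper we suppose that there is a map as in theorem 1 with
$$d\leq 2n-n^{3/4}\ .$$
Numerical inequalities that follow from this for large $n$ are used without comment.

Let $K=\bbC(B)$, let $k$ be an algebraic closure, and put $\Omega=\Omega^1_{k/\bbC}$. An index $i\in\{1,\dots,d\}$ denotes the image of a function or form under the $i$-th $K$-embedding $\bbC(X)\to k$. Traces of holomorphic forms are holomorphic. Hence
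\begin{equation}\label{trace}
\textstyle\sum_i\omega_i=0\qquad\mbox{for all }\omega\in H^0(X,\Omega_X^j),\ j>0\ .
\end{equation}
Fix a space $H$ of holomorphic $1$-forms on $X$ with a basis satisfying $\alpha^1\wedge\dots\wedge\alpha^n\neq0$. Let $U$ be the $2n$-dimensional vector space over $k$ with dual $U^*=(H\otimes k)\oplus\Omega$. Define $ev_i:U^*\to\Omega$ by
$$ev_0(\alpha,\varphi)=\varphi\ ,\qquad ev_i(\alpha,\varphi)=\alpha_i+\varphi\quad(1\leq i\leq d)\ ,$$
and let $L_i\subset U$ be the $n$-dimensional subspace with $L_i^\perp=\ker(ev_i)$. Then $L_i\cap L_0=0$ for $i\geq1$. The group $Gal(k/K)$ acts semilinearly on $U$, fixes $L_0$, and permutes $L_1,\dots,L_d$ transitively.

After trivializing $\bigwedge^n\Omega$ over $K$, the map $\bigwedge^nev_i$ is a Pl\"ucker vector $\ell_i\in\bigwedge^nU$ of $L_i$, and \eqref{trace} gives
\begin{equation}\label{rel}
\ell_1+\dots+\ell_d=d\,\ell_0\ .
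\end{equation}
Say that two subspaces {\it meet} if their intersection is nonzero. Then \eqref{rel} implies

\medskip
(CB)\quad {\it An $n$-dimensional subspace of $U$ which meets $d$ of the spaces $L_0,\dots,L_d$ meets all of them. The same holds for the $L_i^\perp$ in $U^*$.}

\medskip
We use two classical facts of linear algebra. {\it Rado's theorem} [R]: finitely many subspaces of a vector space have linearly independent representatives if and only if, for all $j$, any $j$ of them span a space of dimension at least $j$. {\it Kronecker's normal form} [G, chapter XII] has the following consequence. For a pencil of linear maps $\Phi(t)=\Phi_0+t\Phi_1$ on a vector space $E$, the kernels at general $t$ extend to a subbundle $\cE=\bigoplus\cO(-\epsilon_j)$ of $E\otimes\cO_{\bbP^1}$. The $\sum(\epsilon_j+1)$ coefficient vectors of the generators of these summands are linearly independent, and for $t_0\in k$
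\begin{equation}\label{kron}
\ker\Phi(t_0)\ \cap\sum_{t\in k\setminus\{t_0\}}\ker\Phi(t)\ \subset\ \cE(t_0)\ .
\end{equation}
Here $\cE(t_0)$ denotes the fiber at the point $t_0$.

\head{\S2 General position of the fibers}
Put $r=\lceil4\sqrt n\,\rceil$.

\stat{Lemma 1} {\it Let $J\subset\{0,\dots,d\}$ have $\sigma\geq2$ elements, and put $\delta=\dim\bigcap_{i\in J}L_i$. Then
\begin{enumerate}
\item[(a)] $\delta=0$ if $\sigma>d-n$,
\item[(b)] $\delta\leq4n/\sigma$ if $\sigma\geq6$,
\item[(c)] $\delta\leq n-r-4$.
\end{enumerate}
The same holds for the spaces $L_i^\perp$.}

\pf We may assume $0\notin J$. By (CB) there is no set of at most $n$ vectors, independent modulo $L_0$, such that each of $L_1,\dots,L_d$ contains one of them. In particular $d>n$. If one of the assertions fails, we construct such a set. We use that a subspace of dimension $>m$ of some $L_i$, $i\geq 1$, contains a vector that is independent of $m$ given vectors modulo $L_0$.

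For (a) take one vector for all of $J$, and one for each other index.

For (b) put $m=\lceil(d/\sigma)\log6\rceil$, so that $\delta>4n/\sigma$ implies $\delta\geq m$. By averaging, there are $m$ conjugates of $J$ which leave at most $d(1-\sigma/d)^m\leq d/6$ indices uncovered. Take one vector for each of these conjugates, and then one for each uncovered index. Their number is at most $0.47d+1\leq n$.

For (c) join $i$ and $j$ by an edge if $\dim(L_i\cap L_j)\geq n-r-3$, and suppose there is an edge. By transitivity no vertex of $\{1,\dots,d\}$ is isolated. For a connected set of at most $6$ vertices, the intersection has dimension at least $n-5(r+3)$. So by (b) each component of the graph has at most $5$ vertices. There are at most $d/2\leq n-5(r+3)$ components, and we take one vector for each.

Only (CB), transversality to $L_0$ and transitivity were used, and these also hold for the $L_i^\perp$. \qed

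\medskip
Together (a), (b) and (c) give $\delta\leq\max(0,n-r-\sigma+1)$. So for nonempty $J$ and $a\notin J$ the restrictions to $L_a$ satisfy
\begin{equation}\label{gp}
\dim\sum_{b\in J}L_b^\perp\vert_{L_a}\ \geq\ \min(n,\,r+|J|)\ .
\end{equation}

\head{\S3 Construction of a rational curve}
1) Fix $\Gamma\subset\{1,\dots,d\}$ with $n-r$ elements. Let $\varphi=(\varphi_b)$ be a general point of $\prod_{b\in\Gamma}L_b^\perp$, and put
$$Q=\bigcap_{b\in\Gamma}\ker(\varphi_b)\ ,\qquad E_a=L_a\cap Q\quad(a\notin\Gamma)\ .$$
For any indices $a\neq c$, the $\varphi_b$ with $b\neq a$, together with $r$ general elements of $L_c^\perp$, are independent on $L_a$. This follows from \eqref{gp} and Rado's theorem. Hence
\begin{equation}\label{dims}
\begin{array}{lll}
\dim E_a=r\ ,& E_a\cap L_c=0&(a\notin\Gamma,\ c\neq a)\ ,\\[2pt]
\dim(L_b\cap Q)=r+1\ ,&\dim(L_b\cap L_c\cap Q)\leq1&(b\in\Gamma,\ c\neq b)\ .
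\end{array}
\end{equation}

The spaces $E_a$ with $a\notin\Gamma\cup\{0\}$ do not have representatives that are independent modulo $L_0$. Otherwise these would lie in a complement of $L_0$ contained in $Q$. But every $n$-dimensional subspace of $Q$ meets $L_b$ for $b\in\Gamma$, and this contradicts (CB).

Write $g(A)=\dim\sum_{a\in A}E_a$. By Rado's theorem there is therefore a set $A\subset\{0,\dots,d\}\setminus\Gamma$ with $|A|\geq2$ and $g(A)\leq r+|A|$. We fix a {\it minimal} set $A$ with these two properties; the same set serves for all general $\varphi$. Put $E=\sum_{a\in A}E_a$. By \eqref{dims} we have $g(A)\geq2r$, hence
$$r\leq|A|\leq d+1-n+r\leq n-2r\ .$$
Minimality gives $g(A\setminus\{a\})\geq r+|A|$. So $\dim E=r+|A|$, and each $E_a$, $a\in A$, is contained in the sum of the others.

\medskip
2) For $u\in E^\perp$ and $a\in A$ there are unique scalars $\lambda_b(a)$ such that
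\begin{equation}\label{lam}
u+\sum_{b\in\Gamma}\lambda_b(a)\,\varphi_b\ \in\ L_a^\perp\ .
\end{equation}
As $u$ varies, the functions $\lambda_b$ form a vector space $\Lambda_b(\varphi)\subset k^A$ containing the constants.

\stat{Lemma 2} {\it Let $\lambda\in\Lambda_b(\varphi)$ be nonconstant, and let $pr_b:U\to U/L_b$ be the projection.
\begin{enumerate}
\item[(a)] There is a pencil $\Phi(t)=\Phi_0+t\cdot pr_b$ such that $\Phi(\lambda(a))$ vanishes on $E_a$ for all $a\in A$.
\item[(b)] $\lambda$ is injective.
\item[(c)] There is a subbundle $\cE'\subset E\otimes\cO_{\bbP^1}$ of rank $10$, whose summands have degree at least $-h$ for $h=|A|/(r-9)$, such that $\dim(\cE'(\lambda(a))\cap E_a)\geq9$ for all $a\in A$.
\end{enumerate}}

\pf Near $\varphi$ the spaces $E^\perp$ form a vector bundle. Extend an element $u$ defining $\lambda$ to a local section. Differentiate \eqref{lam} with respect to $\varphi_b$ in the direction $\xi\in L_b^\perp$, and restrict to $E_a\subset Q$. We find that $\partial_\xi u+\lambda(a)\xi$ vanishes on $E_a$. Since $\partial_\xi u$ is linear in $\xi$, this proves (a).

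Let $\cE$ be the kernel bundle of the restriction of $\Phi(t)$ to $E$. Its rank is at most $\dim(E\cap L_b)\leq r+1$. Suppose a fiber $A_0$ of $\lambda$ has at least two elements. Then $g(A_0)\geq r+|A_0|+1$ by minimality, and \eqref{kron} gives
$$g(A\setminus A_0)\ \leq\ g(A)-g(A_0)+r+1\ \leq\ r+|A\setminus A_0|\ .$$
By minimality $A\setminus A_0$ is a single element $a$. As $E_a$ is contained in the sum of the other spaces, two different members of the pencil vanish on it. So $E_a\subset L_b$, contrary to \eqref{dims}. This proves (b).

Now \eqref{kron} gives $E_a\subset\cE(\lambda(a))$ for all $a\in A$. Hence $\cE$ has rank $r$ or $r+1$, and $\sum\epsilon_j\leq\dim E-r=|A|$. For $\cE'$ take the ten summands with smallest $\epsilon_j$. \qed

\medskip
Let $\Gamma_1$ be the set of $b\in\Gamma$ for which $\Lambda_b(\varphi)$ contains a nonconstant function, and put $s=|\Gamma_1|$.

\stat{Lemma 3} {\it We have $s\geq n-|A|-\sqrt n\geq r$. There are distinct elements $x_i\in k$, $i\in A\cup\Gamma_1$, independent of the general point $\varphi$, such that for $b\in\Gamma_1$ the space $\Lambda_b(\varphi)$ is spanned by the functions $1$ and $a\mapsto1/(x_a-x_b)$.}

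\pf The map $E^\perp\to\bigoplus_b\Lambda_b(\varphi)/k$ has a kernel spanned by the $\varphi_b$ and by $\bigcap_{a\in A}L_a^\perp$. Since $\dim E^\perp=|\Gamma|+n-|A|$, lemma 1(b) gives
\begin{equation}\label{act}
\textstyle\sum_b(\dim\Lambda_b(\varphi)-1)\ \geq\ n-|A|-\sqrt n\ \geq\ r\ .
\end{equation}
So we can fix $\lambda$ and $\cE'$ as in lemma 2. Let $\varphi'$ be a general point differing from $\varphi$ in at most one component. Let $\lambda'\in\Lambda_{c}(\varphi')$ be nonconstant, with pencil $\Phi'(y)$. We claim that $\lambda'$ is a M\"obius transform of $\lambda$.

Let $\Delta\subset\bbP^1\times\bbP^1$ be the set of $(t,y)$ such that $\Phi'(y)$ has rank at most $2$ on $\cE'(t)$, where $\Phi'(\infty)=pr_c$. It is defined by forms of bidegree at most $(3h,3)$, so it has at most $18h<|A|$ isolated points. For $a\in A$, a subspace of dimension $8$ of $\cE'(\lambda(a))$ lies in the space $E_a$ formed with $\varphi'$. On this subspace $\Phi'(\lambda'(a))$ vanishes and $pr_c$ is injective. Therefore $(\lambda(a),\lambda'(a))$ is the one and only point of $\Delta$ over $t=\lambda(a)$.

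One of these points lies on a curve in $\Delta$, and this curve dominates the $t$-line. Over general $t$ there is at most one point of $\Delta$, because two points would force $pr_c$ to have rank at most $4$ on $\cE'(t)$. So the curve is the graph of a rational function $R$ of degree at most $3h$, and $\lambda'=R\circ\lambda$. By symmetry $\lambda=R'\circ\lambda'$ with $\deg R'\leq3h$. Now $R'\circ R$ has degree at most $9h^2$, and it has $|A|>9h^2+1$ fixed points by the choice of $r$. So it is the identity, and the claim follows.

Take $\varphi'=\varphi$. A general linear combination of two M\"obius functions with different poles has degree two, so it cannot agree with a M\"obius function at $|A|$ points. Hence for $c\in\Gamma_1$ the space $\Lambda_c(\varphi)$ is two-dimensional, and its nonconstant elements have a common pole $x_c$ on the $t$-line. With \eqref{act} this gives the bound for $s$. We put $x_a=\lambda(a)$ for $a\in A$.

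Now let one component of $\varphi'$ vary. At the pole of $\Lambda_c(\varphi')$ the map $pr_c$ has rank at most $2$ on $\cE'(t)$. This happens for only finitely many $t$. So the algebraic family $\Lambda_c(\varphi')$ takes finitely many values, and is constant. As this holds for each component, $\Lambda_c$ is independent of $\varphi$.

Clearly $x_c\neq x_a$ for $a\in A$. If $x_b=x_c$ for different $b,c\in\Gamma_1$, then a subspace of dimension $6$ of $\cE'(x_c)$ lies in $L_b\cap L_c\cap Q$, contrary to \eqref{dims}. Finally, change the coordinate so that all $x_i$ are finite. \qed

\stat{Lemma 4} {\it There is a subbundle $S\subset U\otimes\cO_{\bbP^1}$ of rank $n$ and degree $-D$, with $n-\sqrt n\leq D\leq d+1$, and a set $I\subset A\cup\Gamma_1$ with $|I|\geq D$, such that $S(x_i)=L_i$ for $i\in I$.}

\pf Let $\cK\subset U^*\otimes\cO_{\bbP^1}$ be the sheaf of sections whose value at $x_i$ lies in $L_i^\perp$ for all $i\in A\cup\Gamma_1$. The space $H^0(\cK\otimes\cO(s))$ can be identified with the space of expressions
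$$u'+\sum_{b\in\Gamma_1}\frac{\xi_b}{t-x_b}\ ,\qquad u'\in U^*,\ \xi_b\in L_b^\perp\ ,$$
whose value at $x_a$ lies in $L_a^\perp$ for all $a\in A$. By \eqref{lam} and lemma 3, each $u\in E^\perp$ gives such an expression with $\xi_b\in k\varphi_b$. It is zero only if $u$ lies in the span of the $\varphi_b$, and for general $u$ all $\xi_b$ are nonzero. So over a general point of $\prod_{b\in\Gamma_1}\bbP(L_b^\perp)$ we obtain a family of dimension $n-|A|$. Therefore
\begin{equation}\label{count}
h^0(\cK\otimes\cO(s))\ \geq\ (n-1)s+n-|A|\ .
\end{equation}

Let $\cK_0$ be the sum of the summands of $\cK$ of degree at least $-s$. By what we just saw, its image in $U^*$ at $x_b$ is all of $L_b^\perp$ for $b\in\Gamma_1$. So it has rank $n+j$ with $j\geq0$. Write its saturation as $S^\perp$, where $S$ has rank $n-j$ and degree $-D$. Let $\tau$ be the length of $S^\perp/\cK_0$. At each $x_i$ the rank of $\cK_0\to U^*$ is at most $n$, so $\tau\geq j(|A|+s)$. The left side of \eqref{count} equals $(n+j)(s+1)-D-\tau$. Hence
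\begin{equation}\label{deg}
D+\tau\ \leq\ |A|+s+j(s+1)\ .
\end{equation}
A constant section of $S$ lies in $L_b$ for all $b\in\Gamma_1$. By lemma 1(b) the bundle $S$ thus has at most $\sqrt n$ trivial summands, and $D\geq n-j-\sqrt n$. So \eqref{deg} gives
$$n-\sqrt n+j(|A|-2)\ \leq\ |A|+s\ \leq\ |A|+n-r\ ,$$
which forces $j=0$. Now $S(x_i)=L_i$ holds unless $x_i$ lies in the support of $S^\perp/\cK_0$. By \eqref{deg} this leaves at least $|A|+s-\tau\geq D$ indices. \qed

\head{\S4 The curve contains the whole fiber}
Since $|I|>d-n$, lemma 1(a) shows that neither $S$ nor $S^\perp$ has a trivial summand. Write
$$S^\perp=\bigoplus_{j=1}^n\cO(-a_j)\ ,\qquad1\leq a_1\leq\dots\leq a_n\ ,\qquad\sum a_j=D\ .$$
Let $Z=H^0(S^\perp\otimes\cO(1))$ be the space of linear sections $w(t)=w_0+tw_1$, and put $z=\dim Z$. Then
\begin{equation}\label{zb}
z\geq2n-D\geq n^{3/4}-1\ ,\qquad z\geq2n-D+a_n-2\ .
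\end{equation}
For nonzero $w\in Z$ the covectors $w_0,w_1$ are independent, because $S^\perp$ has no constant section.

\stat{Lemma 5} {\it For every $j\in\{0,\dots,d\}$ there is a point $x_j\in\bbP^1$ such that for each nonzero $w\in Z$ the restriction $w(t)\vert_{L_j}$ vanishes exactly at $t=x_j$. Moreover $x_j\neq x_0$ for $j\geq1$.}

\pf First, $w(t)\vert_{L_j}$ vanishes for some $t$. Otherwise $j\notin I$, and $w_0,w_1$ are independent on $L_j$. There are fewer than $n-2$ indices outside $I$. By \eqref{gp} and Rado's theorem we can choose an element of $L_l^\perp$ for each $l\notin I\cup\{j\}$, such that these and $w_0,w_1$ are independent on $L_j$. They lie in a complement of $L_j^\perp$. This complement meets all the other $L_i^\perp$, contrary to (CB).

If $w(t)\vert_{L_0}$ vanished identically, then for $i\in I\setminus\{0\}$ the covector $w(x_i)$ would vanish on $L_0+L_i=U$, so $w=0$. Thus $Z$ embeds into $L_0^*\otimes k^2$ as a linear space of tensors of rank at most one. As $z>2$, these tensors have a common second factor. This gives $x_0$. For $j\geq1$ the covector $w(x_0)\neq0$ does not vanish on $L_j$, and the same argument gives $x_j\neq x_0$. \qed

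\medskip
For $j\in I$ the notation agrees with that of lemma 4. From now on we choose the coordinate so that $x_0=\infty$.

\stat{Lemma 6} {\it The $x_i$ are distinct. After an affine change of $t$, the elements $x_1,\dots,x_d$ are the conjugates of a function $x\in\bbC(X)$.}

\pf An element $\sigma\in Gal(k/K)$ transports $(S,I,Z,x_i)$ to data $(S',I',Z',x'_i)$ of the same kind, with $x'_{\sigma(i)}=\sigma(x_i)$. Put $h=\lceil D/z\rceil\leq3n^{1/4}$. Fewer than $z$ summands of $S$ have degree less than $-h$. On the other hand, for $i\geq1$ the map $w'\mapsto w'_1\vert_{L_i}$ is injective on $Z'$. So for each $i\in I\setminus\{0\}$ there are $w'\in Z'$ and a polynomial section $v$ of $S$ of degree at most $h$ with $w'_1(v(x_i))\neq0$. For all such pairs $(w',v)$ and all $i\in I\setminus\{0\}$ we have
$$w'_0(v(x_i))+x'_i\,w'_1(v(x_i))=0\ .$$
Since $|I|-1>2h$, the rational function $R=-w'_0(v(t))/w'_1(v(t))$ does not depend on the pair. It has degree at most $h$, and $x'_i=R(x_i)$ on $I\setminus\{0\}$. In the same way $x_i=R'(x'_i)$ on $I'\setminus\{0\}$. These two sets have at least $2(n-\sqrt n-1)-d>h^2+1$ common elements. So $R$ is a M\"obius transformation.

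Take $w'\in Z'$ nonzero, and clear the denominator of $w'(R(t))$. We get a linear polynomial that annihilates $S$ at $D-1$ or more points. The summands of $S$ have degree at least $-(D-n+1)$, so this polynomial lies in $Z$. Lemma 5 now gives $x'_j=R(x_j)$ for all $j$. In particular $R(\infty)=\infty$.

Thus the plane spanned by $1$ and $(x_1,\dots,x_d)$ in $k^d=\bbC(X)\otimes_Kk$ is Galois stable. So it is spanned by $1$ and an element $x\in\bbC(X)$. All fibers of $i\mapsto x_i$, $i\geq 1$, then have the same size. There are at least $D-1>d/2$ of them, so this size is one. \qed

\stat{Lemma 7} {\it Let $S\subset U\otimes\cO_{\bbP^1}$ be a subbundle of corank $n\geq2$ and degree $-D$, for a vector space $U$ of any dimension $>D$. Suppose that $S$ and $S^\perp$ have no trivial summand, and that $S^\perp$ has a summand $\cO(-1)$. Then the Pl\"ucker coordinates of $S$ span all polynomials of degree at most $D$.}

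\pf If $D=n$, then $S$ is the kernel bundle of a pencil $U\otimes\cO\to\cO(1)^n$. Its generators have independent coefficient vectors, so all the monomials $1,t,\dots,t^n$ occur as Pl\"ucker coordinates.

Let $D>n$, so that $S$ has rank at least $2$. The linear section of $S^\perp$ recovers $t$ from $S(t)$ for general $t$. So $t\mapsto S(t)$ is birational onto its image. Two general fibers intersect in codimension at least $2$. Indeed, otherwise all fibers would contain a common vector, or would lie in a space of dimension $rank(S)+1$, and both is excluded. Hence for general $t_0$ and general $\varphi\in S(t_0)^\perp$, the restriction of $\varphi$ to $S$ vanishes only at $t_0$, and there to first order.

Its kernel $S_1\subset\ker(\varphi)\otimes\cO$ has degree $-(D-1)$. The bundle $S_1^\perp$ is the elementary modification of $S^\perp$ at $t_0$ in a general direction, which raises the degree of a summand of lowest degree by one. So $S_1$ satisfies the hypotheses. The Pl\"ucker coordinates of $S_1$, multiplied by $t-t_0$, are Pl\"ucker coordinates of $S$. Some coordinate of $S$ is nonzero at $t_0$, and we conclude by induction. \qed

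\stat{Proposition 1} {\it We have $S(x_i)=L_i$ for all $i$, and $D\leq d-1$. Let $\ell(t)$ be a polynomial Pl\"ucker vector of $S$ without zeros, and put $P(t)=\prod_{i=1}^d(t-x_i)$. Then
$$\pi(t):=\sum_{i=1}^d\frac{P(t)}{t-x_i}\,\ell_i\ =\ b(t)\,\ell(t)$$
for a nonzero polynomial $b$. In particular $S$ and $Z$ are defined over $K$.}

\pf Let $J$ be the complement of $I$ in $\{0,\dots,d\}$. By \eqref{zb} we have $z\geq a_n+|J|$. Fix $j\in J$, and for the moment use a coordinate in which all $x_i$ are finite and $x_j=0$. Then $w\mapsto w_1\vert_{L_j}$ is injective on $Z$, while $w_0\vert_{L_j}=0$.

Suppose that a polynomial section $u(t)$ of $S^\perp$ of degree at most $a_n$ satisfies $u(0)\vert_{L_j}\neq0$. Add to it $\sum_{m<a_n}t^mw^{(m)}(t)$ with general $w^{(m)}\in Z$. Then its $a_n+1$ coefficients are independent on $L_j$. They remain independent if we adjoin, for each $l\in J\setminus\{j\}$, the value at $x_l\neq0$ of a further general element of $Z$. All these covectors lie in a complement of $L_j^\perp$, which meets all the other $L_i^\perp$. This contradicts (CB). Hence $S(x_j)=L_j$.

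Return to the coordinate of lemma 6, and write $\ell_i=\gamma_i\ell(x_i)$ for $i\geq1$. The vector $\ell_0$ is proportional to the leading coefficient of $\ell(t)$. By \eqref{rel} and lemma 7, the sum $\sum_i\gamma_ix_i^m$ is zero for $m<D$ and nonzero for $m=D$. So $b=\sum_i\gamma_iP/(t-x_i)$ has degree $d-1-D\geq0$. Now $b\ell$ and $\pi$ have degree less than $d$ and agree at $x_1,\dots,x_d$. \qed

\head{\S5 The pencil}
1) The $\bigwedge^n\Omega$-coordinate of $\pi$ is the derivative $P'$. So the natural map $\Omega\otimes\cO\to S^*$ is generically an isomorphism, and we use it to identify rational sections of $S^*$ with elements of $\Omega\otimes k(t)$. Let $\alpha(t)$ be the section of $S^*$ defined by $\alpha\in H$. Proposition 1 says that
\begin{equation}\label{int}
\alpha^1(t)\wedge\dots\wedge\alpha^j(t)\ =\ \frac{P(t)}{P'(t)}\sum_{i=1}^d\frac{(\alpha^1\wedge\dots\wedge\alpha^j)_i}{t-x_i}
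\end{equation}
for all $\alpha^1,\dots,\alpha^j\in H$. We say that a rational function has {\it order} $a$ if it is asymptotic to a nonzero multiple of $t^{-a}$ at infinity. Each $\alpha(t)$ has order at least $1$. For a basis of $H$, formula \eqref{int} shows that
\begin{equation}\label{det}
\alpha^1(t)\wedge\dots\wedge\alpha^n(t)\ \mbox{ is nonzero and has order at most }d-1\ .
\end{equation}
In particular some $\alpha(t)$ has order exactly $1$. Expanding \eqref{int} at infinity gives $\sum_ix_i^m\omega_i=0$ for $\omega\in\bigwedge^jH$ and $m<j$. As $\omega$ is closed, differentiation gives
\begin{equation}\label{mom}
\textstyle\sum_ix_i^m\,\dd x_i\wedge\omega_i=0\qquad(\omega\in\bigwedge^jH,\ m\leq j-2)\ .
\end{equation}
From now on we also consider forms on $B\times\bbP^1$, with $t$ as coordinate on the second factor. We write $\dd_K$ for the differential with $t$ kept fixed. For a $1$-form $\alpha$ on $X$ put
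$$\eta_\alpha=\sum_{i=1}^d\dlog(t-x_i)\wedge\alpha_i\ .$$

\stat{Lemma 8} {\it There is a closed rational $1$-form $\vartheta_0$ on $B$ such that}
$$\eta_\alpha=(\dlog P+\vartheta_0)\wedge\alpha(t)\qquad\mbox{\it for all }\alpha\in H\ .$$

\pf We interpolate the forms $\dd x_i$. Let $\mu(t)$ be the rational section of $S^*$ determined by
$$P'(t)\,\mu(t)\wedge\omega(t)=\sum_i\frac{P(t)}{t-x_i}\,\dd x_i\wedge\omega_i\qquad\mbox{for all }\textstyle\omega\in\bigwedge^{n-1}H\ .$$
It is defined over $K$, it is regular at $x_i$, and $\mu(x_i)=\dd x_i$. By \eqref{mom} the right side has degree at most $d-n+1$.

A $K$-rational element of $Z$ is an identity $\varphi=\psi_0+x\psi_1$ of forms on $X$, with $\varphi\in\Omega^1_{K/\bbC}$ and $\psi_0,\psi_1\in H\otimes K$. Differentiating it, we see that
\begin{equation}\label{syz}
\mu(t)\wedge\psi_1(t)=(\dd\varphi-\dd\psi_0-t\,\dd\psi_1)(t)
\end{equation}
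holds at $x_1,\dots,x_d$. Here $\dd\psi_0,\dd\psi_1\in\Omega\wedge H$, so the right side is a global section of $\bigwedge^2S^*$. After multiplication with $P'(t)\omega(t)$, $\omega\in\bigwedge^{n-2}H$, both sides are polynomials of degree at most $d-n+1<d$. So \eqref{syz} holds identically.

A basis of $Z$ gives $z$ sections $\psi_1(t)$. The sections $t\psi_1(t)$ take independent values $\varphi$ at infinity, by lemma 5. So \eqref{syz} implies $\mu(t)=O(t)$. If $\mu$ has a pole of multiplicity $p$ at a finite point, then \eqref{syz} shows that the wedge product of the $z$ sections $\psi_1(t)$ vanishes there with multiplicity at least $p(z-1)$. A nonzero section of $\bigwedge^zS^*$ has at most $D$ zeros. Therefore $\mu$, as a section of $S^*$, has at most $\nu=\lfloor d/(z-1)\rfloor\leq3n^{1/4}$ finite poles, counted with multiplicity.

We claim that $b\mu$ has no finite pole. Suppose it has one at $t_0$. The $\bigwedge^nH$-coordinate of $\ell(t)$ has degree at most $d-1-n$. So the image of $H$ in $S^*(t_0)$ spans a space of dimension at least $2n-d+1\geq\nu+2$. Hence we can complete the leading coefficient of $\mu$ to a basis of $S^*(t_0)$ by elements $u_1,\dots,u_{n-1}$ of $H\cup\Omega$, at least $\nu+1$ of which lie in $H$. The function
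$$f(t)=\langle\mu\wedge u_1\wedge\dots\wedge u_{n-1},\pi\rangle/P(t)$$
then has a pole at $t_0$, and it is $O(t^{-\nu-1})$. For $0\leq m<\nu$ the form $t^mf\,\dd t$ is regular at infinity, and its residues at the $x_i$ add up to zero by \eqref{mom}. So its residues at the other poles add up to zero as well. These poles have total multiplicity at most $\nu$, so the principal parts of $f$ there vanish. This is a contradiction, and the claim follows.

It follows that $P'\mu$ and $P'\mu\wedge\alpha(t)$ are polynomials in $t$, of degree at most $d$ and $d-1$ respectively. At $x_i$ the first takes the value $P'(x_i)\dd x_i=-(\dd_KP)(x_i)$. So $P'\mu=-\dd_KP-P\vartheta_0$ for some $\vartheta_0\in\Omega^1_{K/\bbC}$, that is,
$$\vartheta:=\dlog P+\vartheta_0=\frac{P'}{P}\,(\dd t-\mu(t))\ .$$
Both $P\vartheta\wedge\alpha(t)$ and $P\eta_\alpha$ have coefficients that are polynomials of degree less than $d$, and they agree at all $x_i$. So they are equal. Finally, differentiating $\vartheta\wedge\eta_\alpha=0$ gives $\dd\vartheta_0\wedge\alpha(t)=0$ for all $\alpha\in H$. Since $n\geq3$, this implies $\dd\vartheta_0=0$. \qed

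\medskip
2) Call a holomorphic $1$-form $\beta$ on $X$ {\it admissible} if $\sum_i\beta_i=0$ and $\vartheta\wedge\eta_\beta=0$. The forms in $H$ are admissible. Arnold's relation among the logarithmic differentials of $t-x_i$, $t-x_j$ and $x_i-x_j$ gives $\vartheta\wedge\eta_\beta=-\sum_i\dlog(t-x_i)\wedge\Theta_i(\beta)$, where
$$\Theta_i(\beta)=\vartheta_0\wedge\beta_i+\sum_{j\neq i}\dlog(x_i-x_j)\wedge(\beta_i-\beta_j)\ .$$
So the second condition means that all $\Theta_i(\beta)$ vanish.

We need a residue computation for admissible $\beta$. Consider a prime divisor, with valuation $v$, on a smooth variety whose function field contains all $x_i$ and $K$. Suppose that $\vartheta_0$ has at most a simple pole along it, with residue $\gamma$, and let $\bar\beta_i$ be the restriction of $\beta_i$ to it. For a rational function $y$ put $v_i=v(y-x_i)$, and for real $\rho$ put
$$p(\rho)=\gamma+\sum_i\min(\rho,v_i)\ ,\qquad q(\rho)=\sum_i\min(\rho,v_i)\,\bar\beta_i\ .$$
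These functions are piecewise linear with breaks at integers, and $q=0$ for $\rho\ll0$. For nonintegral $\rho$ let $J=\{i\mid v_i>\rho\}$. Then $v(x_i-x_j)=v_j$ for $i\in J$ and $j\notin J$. So the sum of the residues of $\Theta_i(\beta)$ over $i\in J$ equals $pq'-p'q$. Hence
\begin{equation}\label{res}
q/p\ \mbox{ is constant on every interval where }p\neq0\ .
\end{equation}

\stat{Lemma 9} {\it We have $\vartheta_0=\dlog\kappa$ for some $\kappa\in k^*$.}

\pf Let $W$ be a smooth projective model of $K(x_1,\dots,x_d)$. Its Albanese map is generically finite. Call a prime divisor on $W$ {\it contracted} if all $\alpha_i$, $\alpha\in H$, restrict to zero on it. We may have chosen any $H$ in \S1, but the present one need not contain all forms. So we first note that the Albanese map $alb$ of $W$ has generically finite restriction to a divisor only if it has rank $n-1$ there, and we treat all holomorphic forms on $X$ at once, as follows.

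Every holomorphic $1$-form $\beta\neq 0$ on $X$ is admissible. Indeed, suppose $\beta\notin H$. Then $\beta$ spans, together with a suitable hyperplane $H_0\subset H$, a space $H'$ as in \S1. Let $x',Z'$ be attached to $H'$. On a subspace of $Z'$ of codimension at most $2$, the coefficients $\psi_0,\psi_1$ lie in $H_0\otimes k$. Its elements are linear polynomials $w'(t)$ with values in $U^*$ such that $w'(t)\vert_{L_i}$ vanishes exactly at $x'_i$. The first argument in the proof of lemma 6, with $h=\lceil3n^{1/4}\rceil$ and all indices, gives $x'=R(x)$ with $\deg R\leq h$, and symmetrically. So $R$ is a M\"obius transformation, and as in that proof it is affine. An affine change of $x$ and $t$ does not change $\eta_\alpha$. So we may take $x'=x$. The forms $\vartheta_0$ for $H$ and $H'$ agree, since their difference is annihilated by $\alpha(t)$ for all $\alpha\in H_0$. Lemma 8 for $H'$ now shows that $\beta$ is admissible.

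Consider the generically finite map $W\to Alb(X)^d$ given by the $d$ embeddings, and a prime divisor that is not mapped to a point. Then $\bar\beta_i\neq0$ for some $i$ and some $\beta$. As $\vartheta_0$ is closed, the leading term of a pole along this divisor is conormal to it. So $\Theta_i(\beta)=0$ shows that the pole is at most simple. Take $y=x_i$ in \eqref{res}. Then $q'=\bar\beta_i\neq0$ for $\rho\gg0$. So $q$ has a first break, and $p$ vanishes there. Hence $\gamma\in\bbQ$.

The residue divisor of $\vartheta_0$ is zero in $H^2(W,\bbC)$. Apply to its coefficients a $\bbQ$-linear map $\bbC\to\bbQ$ that vanishes on $\bbQ$. The result is a numerically trivial divisor whose components are mapped to points, so it is zero by the negativity lemma. Thus all residues are rational, on $W$ and therefore on $B$. Since $H^1(B,\bbC)=0$, we get $\vartheta_0=\frac1m\dlog f+\dd f_1$ with $f,f_1\in K$. The poles of $f_1$ on $W$ are mapped to points. So $f_1$ is regular in codimension one on the Stein factorization of $W\to Alb(X)^d$, and hence constant. Take $\kappa=f^{1/m}$. \qed

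\medskip
3) Let $B'$ be a smooth projective model of $K(\kappa)$. From now on $P$ denotes the polynomial $\kappa\prod(t-x_i)$, so that $\vartheta=\dlog P$. Resolve its indeterminacy on $B'\times\bbP^1$ to get a morphism
$$P:Y\longrightarrow\bbP^1$$
from a smooth projective variety. The general fiber $X_c$ is smooth, possibly disconnected, and has degree $d$ over $B'$. We define $\eta_\beta$, $\Theta_i(\beta)$ and admissibility for holomorphic $1$-forms on $X_c$ as above, using $P-c$ and its roots. The form $\vartheta_0=\dlog\kappa$ stays the same.

\stat{Proposition 2} {\it Let $\beta$ be admissible on a general fiber $X_{c_0}$, or on $X$ with $c_0=0$. Then $\eta_\beta=\dlog(P-c_0)\wedge\beta(t)$, where $P'(t)\beta(t)\in\Omega[t]$ has degree at most $d-2$. The form $\eta_\beta$ is regular on $Y\setminus P^{-1}(c_0)$. The restriction $\beta^c$ of $\beta(t)$ to a general fiber $X_c$ is holomorphic and admissible.}

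\pf Here let $x_i$ denote the roots of $P-c_0$. The first assertion follows from admissibility, with $P'\beta(t)=\sum_i\beta_i\,(P-c_0)/(t-x_i)$.

On a generically finite cover of $Y$ the form $\eta_\beta$ is logarithmic. Consider a divisor with $v(P-c_0)\leq0$, and take $y=t$ in \eqref{res}. Then $p(\rho)<0$ for $\rho<\max v_i$, so $q$ vanishes identically. For large $\rho$ the value $q(\rho)$ is the residue of $\eta_\beta$. So $\eta_\beta$ is regular away from $P^{-1}(c_0)$. Therefore $\beta^c$ is holomorphic on smooth fibers with $c\neq c_0,\infty$.

Its trace vanishes by the degree bound. The coefficients of $(P-c_0)\eta_\beta$ are polynomials of degree less than $d$. So partial fractions give $\dlog(P-c)\wedge\beta(t)=\eta_{\beta^c}$, and $\beta^c$ is admissible. \qed

\head{\S6 The proof of theorem 1}
We will contradict the following observation.

\stat{Lemma 10} {\it There is no matrix over $\bbQ$ whose eigenvalues are roots of unity $\exp(\pm2\pi i\theta)$ with $0<\theta\leq(d-n)/d$, and for which some $\theta$ is at most $1/d$.}

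\pf An eigenvalue with $\theta\leq1/d$ has order $N\geq d$, and all primitive $N$-th roots of unity are eigenvalues. Some integer in $[N/2-2,N/2)$ is prime to $N$. So $(d-n)/d\geq1/2-2/d$, which means $d\geq2n-4$. \qed

\medskip
Let $t_1,t_2,\dots\in k$ be the distinct zeros of $P'$, and let $c_j=P(t_j)$ be the critical values. Notice that $\dd c_j=(\dd_KP)(t_j)$. By an affine change of $t$ over $k$ we get a coordinate $y$ in which $P$ is monic with root sum zero. By the Riemann existence theorem, only finitely many such polynomials have given critical values. So in the coordinate $y$ the coefficients of $P$ are algebraic over $\bbC(c_1,c_2,\dots)$.

\stat{Lemma 11} {\it The forms $\dd c_j$ either span $\Omega$ or are all zero.}

\pf Suppose they span a space of dimension $n-f$, with $0<f<n$. On a generically finite cover of $B'$ where everything is defined, consider the map given by the coefficients of $P$ in the coordinate $y$. Let $F$ be a smooth projective model of a component of a general fiber. It has dimension $f$, and along $F$ the polynomial $P$ is a fixed polynomial $P_F\in\bbC[y]$. Each $y\in\bbC$ defines a map $\iota_y:F^\circ\to X_{P_F(y)}$ on a fixed dense open subset of $F$. For $\alpha\in H$ and general $y$ we have $\iota_y^*\alpha^{P_F(y)}=\alpha(y)\vert_F$.

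At least $n-f$ of the $c_j$ are nonconstant. The value on $F$ of such a $c_j$ is a general point of $\bbP^1$, near which the family $X_c$ is topologically trivial. So for $y$ near the corresponding critical point, the map $\iota_y^*$ on integral cohomology is independent of $y$. Holomorphic forms on $F$ inject into $H^1(F^\circ,\bbC)$. Hence near this point $\alpha(y)\vert_F$ depends only on $P_F(y)$.

By L\"uroth's theorem, $P_F$ and the coefficients of all $\alpha(y)\vert_F\in H^0(F,\Omega^1_F)\otimes\bbC(y)$ generate a field $\bbC(R)$. As this field contains a nonconstant polynomial, $R$ can be chosen to be a polynomial. We have shown that $R$ has at least $n-f$ critical points, so $\deg R\geq n-f+1$. The forms $\alpha(y)\vert_F$ vanish at infinity, so they have order at least $\deg R$. Therefore the wedge product in \eqref{det} has order at least
$$f(n-f+1)+(n-f)=n+f(n-f)\geq2n-1\ ,$$
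a contradiction. \qed

\medskip
{\it First case: all $\dd c_j$ vanish}. Then the roots of $P$ are constants in the coordinate $y$. Normalize $x$ to have trace zero. Then all $x_i/x_1$ lie in $\bbC$. So $\bbC(X)/K$ is cyclic and $x^d\in K$. Say that a holomorphic $1$-form $\beta\neq 0$ on $X$ has weight $a\in\{1,\dots,d-1\}$ if $x^a\beta$ is Galois invariant. By \eqref{trace} such forms span $H^0(X,\Omega^1_X)$, and the weights of forms with nonzero wedge product never add up to $d$.

Let $\alpha=\sum_a\alpha^{(a)}$ be the decomposition by weights. Then \eqref{int} reads $\alpha(t)=\sum_a(x/t)^a\alpha^{(a)}$. So \eqref{det} yields $n$ forms with nonzero wedge product whose weights have sum at most $d-1$. One of these weights is $1$.

Let $\beta$ have weight $a$. It has nonzero wedge product with $n-1$ of these forms, whose weights have a sum $\Sigma$ with $n-1\leq\Sigma<2(n-1)$. If $m$ positive integers have sum less than $2m$, then every integer between $0$ and this sum is a subset sum; this follows by induction on $m$, removing the largest one. Hence $d-a>\Sigma$, and so $a\leq d-n$. The action of a suitable generator of the Galois group on $H^1(X,\bbQ)$ now contradicts lemma 10.

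\medskip
{\it Second case: the $\dd c_j$ span $\Omega$}. We may assume that $\dd c_1,\dots,\dd c_n$ is a basis. Let $\beta\neq0$ be admissible on a general fiber $X_{c_0}$, and put $G(t)=P'(t)\beta(t)$. Since $\eta_\beta$ has no pole along $t=t_j$, we have $\dd c_j\wedge G(t_j)=0$. If $\deg G\leq n-2$, then $G(t_1),\dots,G(t_n)$ satisfy a linear relation with all coefficients nonzero. They would all be zero, and so would $G$. Hence $\deg G\geq n-1$, that is,
\begin{equation}\label{ord}
\beta(t)\ \mbox{ has order at most }d-n\ .
\end{equation}

The admissible forms come from a rational variation of Hodge structure. Indeed, pass to a smooth open part of a splitting variety of $P-c$ over $B'$, on which $\kappa$ and the differences of the roots are units. The formulas for $\sum_i\beta_i$ and for $\Theta_i(\beta)/2\pi\sqrt{-1}$ define maps from $H^1(X_c,\bbQ)$ to the rational cohomology of this open part. Up to Tate twist they are morphisms of mixed Hodge structures. So their common kernel $\bbV_c$ is a Hodge substructure. Logarithmic forms inject into cohomology [D, 3.2.13--14], so $\bbV_c^{1,0}$ is exactly the space of admissible forms. By generic topological triviality, the $\bbV_c$ form a local system over a Zariski open subset of $\bbP^1$. Let $T$ be its monodromy at infinity.

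We use the monodromy theorem and Schmid's norm estimates [S] in the following form. The eigenvalues of $T$ are roots of unity $\exp(2\pi i\theta_j)$ with $0\leq\theta_j<1$. For a suitable orientation of the loop, the canonical extension of $\bbV\otimes\cO$ at infinity has a frame $e_j$, indexed by these eigenvalues, such that the Hodge norm satisfies
$$\Big\Vert\sum_jf_je_j\Big\Vert=|c|^{o(1)}\max_j\,|f_j|\,|c|^{-\theta_j}\qquad(c\to\infty)\ .$$
We compute the Hodge norm with a K\"ahler form on $Y$. The form $\eta_\beta$ is regular near the fiber over infinity, and $|P|^\varepsilon$ is integrable there for small $\varepsilon>0$. By Fubini's theorem, $|c|^{\varepsilon-2}\Vert\beta^c\Vert^2$ is integrable near infinity in the $c$-plane. So the coefficients of $\beta^c$ in the frame are meromorphic, and
$$\Vert\beta^c\Vert=|c|^{-\theta(\beta)+o(1)}\qquad\mbox{with }\theta(\beta)>0\ .$$
On the other hand, over a small general ball in $B'$ the fiber $X_c$ has a sheet on which $|t|$ is comparable to $|c|^{1/d}$. If $\beta(t)$ has order $a$, then integration over this sheet gives $\Vert\beta^c\Vert\geq const\cdot|c|^{-a/d}$. With \eqref{ord} we obtain
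$$0<\theta(\beta)\leq(d-n)/d<1/2\ .$$
If $\beta=\alpha^{c_0}$, where $\alpha\in H$ and $\alpha(t)$ has order $1$, then $\beta(t)=\alpha(t)$ and $\theta(\beta)\leq1/d$.

The function $\theta$ filters $\bbV_{c_0}^{1,0}$. Taking leading coefficients embeds the graded piece of level $\theta$ into the span of those $e_j$ for which $\theta_j=\theta$. This accounts for $\dim\bbV_{c_0}^{1,0}$ eigenvalues of $T$, all in the open upper half plane. Their complex conjugates are the remaining ones. So $T$ contradicts lemma 10, and theorem 1 is proved. \qed

\end{document}
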